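\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Iterated partial sums, Painlev\'e I,\\ and the limit law of convex regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exact identities for Gaussian iterated partial sums constrained
to stay positive. They imply that the area under an excursion of
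integrated Brownian motion is governed by the tritronqu\'ee solution of
the first Painlev\'e equation, much as the Brownian excursion area is
governed by the Airy function. We then apply them to the invelope $H$ of
Groeneboom, Jongbloed and Wellner, whose second derivative is the limit of
convex least squares and log-concave maximum likelihood estimators. We show
that $H$ touches the underlying process only at isolated points, so that
it is a cubic spline, and we determine the law of $H''$. On a circle the
joint density of all knots and heights is an explicit product of
Painlev\'e weights, a determinant and a Gaussian factor. On the line there
are in addition two boundary factors, given by the unique non-negative
solution of an explicit linear integral equation.
\end{abstract}

\section{Introduction}

Let $S_n=X_1+\cdots+X_n$ be a random walk with zero-mean steps and let
$S_n^{(2)}=S_1+\cdots+S_n$. The decay of the persistence probabilities
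\[
p_n^{(2)}=\PP\Big(\max_{1\le k\le n}S_k^{(2)}<0\Big)
\]
is by now well understood. Sinai \cite{Sinai} found that
$p_n^{(2)}\asymp n^{-1/4}$ for the simple walk, and Dembo, Ding and Gao
\cite{DDG} proved this whenever $0<\EE X_1^2<\infty$. With $2+\delta$
moments, Denisov and Wachtel \cite{DW} obtained exact asymptotics, and
B\"ar, Duraj and Wachtel \cite{BDW} obtained the scaling limit of the
conditioned path.

For ordinary partial sums one knows much more than a rate of decay. There
are exact identities, going back to Sparre Andersen and Spitzer
\cite{Spitzer}, which describe the whole convex minorant of the walk, or
equivalently the least squares fit of an increasing sequence to
$\{X_i\}$. In the continuum, Airy functions give both the law of the
excursion area \cite{Louchard} and, by a theorem of Groeneboom \cite{G89},
the law of the convex minorant of Brownian motion with parabolic drift.
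The latter is the limit law of monotone regression. It is suggested in
\cite{DDG} that identities might also exist for iterated sums. We find
such identities for Gaussian steps, and use them to obtain the second
order counterparts of these two continuum results.

At second order one fits a convex sequence in place of an increasing one.
The limiting object was constructed by Groeneboom, Jongbloed and Wellner
\cite[Theorem 2.1]{GJWa}. Fix $\gamma>0$ (they take $\gamma=24$, and other
values follow by scaling). Let $B$ be a two-sided Brownian motion and
$Y(t)=\int_0^tB(s)ds+\gamma t^4/24$. Then there is an almost surely unique
function $H$, the \emph{invelope} of $Y$, such that
\[
H\ge Y,\qquad H''\text{ is convex},\qquad \int (H-Y)\,dH'''=0 .
\]
Put $\xi=B'$, $Z=H-Y$ and $y(t)=H''(t)-\gamma t^2/2$. These conditions say
that $y$ and $Z$ are continuous and that, in the sense of distributions,
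\begin{equation}\label{system}
y=\xi+Z'',\qquad \mu:=y''+\gamma\ge0,\qquad Z\ge0,\qquad \int Z\,d\mu=0 .
\end{equation}
We call the points of the support of $\mu$ \emph{knots}. After scaling,
$(H''(0),H'''(0))$ is the limit in law of the error of the convex least
squares estimator and of its derivative \cite{GJWb}. It plays the same
role for the log-concave maximum likelihood estimator \cite{BRW}.

Two questions go back to \cite{GJWa} (see also the survey \cite{GJ}). Are
the points where $H$ touches $Y$ isolated? Can the law of $H''$ be
described analytically, as in \cite{G89}? To our knowledge both have
remained open. Integrated Brownian motion conditioned to stay positive was
studied in \cite{GJW99}. For the convex minorant of integrated Brownian
motion with parabolic drift, the answer to the first question is negative,
as the contact set has dimension $1/2$ \cite{SinaiB,Bertoin}. Our main
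result answers both questions for the invelope.

The role of the Airy function is taken by the solution $\psi$ of
\begin{equation}\label{PI}
\frac{\gamma}{6}\psi''(a)+\psi(a)^2=2a,\qquad
\psi(a)=\sqrt{2a}+O(a^{-2})\quad\text{as }a\to+\infty .
\end{equation}
There is at most one such solution. Indeed, the difference of two of them
solves $\delta''+\frac{12}{\gamma}(\sqrt{2a}+O(a^{-2}))\delta=0$, and by
the Liouville--Green approximation every non-zero solution of this
equation oscillates with amplitude of order $a^{-1/8}$. Explicitly,
$\psi(a)=-\gamma\beta^2U(\beta a)$ with $\beta=(12/\gamma^2)^{1/5}$, where
$U$ is Boutroux's tritronqu\'ee solution of the Painlev\'e I equation
$U''=6U^2-x$ (see \cite{JK}). Define $w$ by
\begin{equation}\label{wdef}
\int_0^\infty e^{-a\ell}\,\ell^2w(\ell)\,d\ell=\psi'(a),\qquad a>0 .
\end{equation}
Theorem \ref{thm-area} below shows that there is a positive continuous
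function $w$ with this property. Let $q_{x,s}(t)=x+st-\gamma t^2/2$ and
\[
T(\ell)=\begin{pmatrix}\ell/3&\ell^2/12\\1&\ell/3\end{pmatrix},\quad
J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
Q(x,s,\ell)=\ell^2w(\ell)\,e^{-\frac12\int_0^\ell q_{x,s}^2}\;T(\ell).
\]
Given points $t_0<\cdots<t_n$ and heights $y_0,\ldots,y_n$, we write
$\ell_i=t_i-t_{i-1}$. We denote by $\bar y$ the continuous function with
$\bar y(t_i)=y_i$ and $\bar y''=-\gamma$ between the points. We say that
$t_i$ is a \emph{kink} if $\bar y'(t_i+)>\bar y'(t_i-)$.

\begin{theorem}\label{thm-main}
{\rm(a)} Almost surely, $\{t:H(t)=Y(t)\}$ is locally finite, is unbounded
in both directions, and equals the set of knots. In particular $H$ is a
cubic spline.

{\rm(b)} The equation
\begin{equation}\label{Geq}
G(x,s)=\int_s^\infty ds'\int_0^\infty d\ell\;Q(x,s',\ell)\,
G\big(q_{x,s'}(\ell),\,s'-\gamma\ell\big)
\end{equation}
has a non-zero, almost everywhere finite solution
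$G:\RR^2\to[0,\infty]^2$. It is unique up to a constant factor and null
sets.

{\rm(c)} The factor can be chosen so that the following holds for every
$r\ge0$. Let $t_0<\cdots<t_n$ be the knots from the last one in
$(-\infty,-r]$ to the first one in $(r,\infty)$, and let $y_i=y(t_i)$.
Then the law of $(n;t_0,\ldots,t_n;y_0,\ldots,y_n)$ has the Lebesgue
density
\begin{equation}\label{line}
G\big(y_0,-\bar y'(t_0+)\big)^{\!\top}J\,T(\ell_1)\cdots T(\ell_n)\,
G\big(y_n,\bar y'(t_n-)\big)\;
e^{-\frac12\int_{t_0}^{t_n}\bar y^2}\prod_{i=1}^n\ell_iw(\ell_i)
\end{equation}
on the set where $t_0\le-r<t_1$, $t_{n-1}\le r<t_n$ and
$t_1,\ldots,t_{n-1}$ are kinks.
\end{theorem}

\begin{remark}
Take $r=0$ and write $q=q_{x,s}$. We find that the density of
$(H''(0),H'''(0))$ at $(x,s)$ is
\[
\int_0^\infty\!\!\int_0^\infty
G\big(q(-u),-q'(-u)\big)^{\!\top}J\,
Q\big(q(-u),q'(-u),u+v\big)\,G\big(q(v),q'(v)\big)\,du\,dv .
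\]
This fixes the normalization of $G$. The proof constructs $G$ as a
convergent series with explicit non-negative terms. We do not have a
closed form for it.
\end{remark}

We deduce Theorem \ref{thm-main} from its periodic version, in which no
boundary factor appears.

\begin{theorem}\label{thm-circle}
Let $\xi$ be white noise on the circle $\RR/L\ZZ$. Almost surely
\eqref{system} has a unique solution, and this solution has finitely many
knots $0\le t_1<\cdots<t_k<L$, with $k\ge1$. Put $y_i=y(t_i)$,
$t_0=t_k-L$ and $y_0=y_k$, and extend $\bar y$ periodically. Then
$(k;t_1,\ldots,t_k;y_1,\ldots,y_k)$ has the density
\begin{equation}\label{circle}
\Big[\tr\big(T(\ell_1)\cdots T(\ell_k)\big)
-2\prod_{i=1}^k\Big(-\frac{\ell_i}{6}\Big)\Big]\;
e^{-\frac12\int_0^L\bar y^2}\prod_{i=1}^k\ell_iw(\ell_i)
\end{equation}
on the set where every $t_i$ is a kink.
\end{theorem}

The function $w$ comes from a persistence problem. From now on the $X_i$
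are standard normal, with density $\varphi$.

\begin{theorem}\label{thm-area}
Conditionally on $S_1^{(2)},\ldots,S_{n-1}^{(2)}>0$ and
$S_n^{(2)}=S_{n+1}^{(2)}=0$, the area
$\cA_n=n^{-5/2}\sum_{k\le n}S_k^{(2)}$ converges in law to a variable
$\cA$. Its Laplace transform $\Lambda(x)=\EE e^{-x\cA}$ satisfies
\begin{equation}\label{area}
\int_0^\infty\Big(1-e^{-a\ell}\Lambda(\gamma\ell^{5/2})\Big)
\frac{d\ell}{\sqrt{2\pi\ell^3}}=\psi(a),\qquad a>0 .
\end{equation}
Consequently \eqref{wdef} holds with
\begin{equation}\label{wLambda}
w(\ell)=(2\pi)^{-1/2}\ell^{-5/2}\Lambda(\gamma\ell^{5/2}).
\end{equation}
\end{theorem}

\begin{remark}
Expanding \eqref{PI} and \eqref{area} in powers of $\gamma$ gives
\[
\EE(12\cA)^k=\frac{k!\sqrt\pi\,d_k}{2^{(7k-4)/2}\,\Gamma(\frac{5k-1}2)},
\qquad d_k=2(5k-4)(5k-6)d_{k-1}+\sum_{i=1}^{k-1}d_id_{k-i},
\]
with $d_1=1$. Thus $\EE\cA=\sqrt{2\pi}/48$ and $\EE\cA^2=7/2160$. The same
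recursion occurs in the work of Chassaing and Janson \cite{CJ} on the
Wiener index of random trees.
\end{remark}

\begin{remark}
Let $x_0=-2.384\ldots$ be the largest real pole of $U$ (see \cite{JK}).
Then
\[
\log\Lambda(x)\sim x_0\,(x^2/12)^{1/5}\qquad\text{as }x\to\infty .
\]
This is the exact free energy of the continuum one-dimensional
$\nabla^2$-field pressed against a hard wall by a constant force. To prove
it, take $\gamma=\sqrt{12}$, so that $\beta=1$. Since $w\ge0$, the
integral \eqref{wdef} converges down to the first real singularity of
$\psi'$, which is a triple pole at $x_0$. Karamata's theorem gives
$\int_0^Le^{-x_0\ell}\ell^2w(\ell)d\ell\sim cL^3$ with $c>0$. As $w$ is
decreasing, it follows that $\log w(\ell)\sim x_0\ell$.
\end{remark}

All three theorems rest on the identities mentioned above. Let
$\Delta z_j=z_{j+1}-2z_j+z_{j-1}$ on the cycle $\ZZ_n$, $n\ge3$. For
$g\ge0$ and a non-empty set $A\subset\ZZ_n$ with successive gaps
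$n_1,\ldots,n_k$, put
\[
\cW_g(n_1,\ldots,n_k)=\int_{(0,\infty)^{A^c}}e^{-g\sum_jz_j}
\prod_{j\in\ZZ_n}\varphi(\Delta z_j)\prod_{j\notin A}dz_j,
\qquad z=0\text{ on }A .
\]
This is the weight of the periodic iterated sums which vanish on $A$ and
are positive elsewhere, penalized by their area.

\begin{proposition}\label{prop}
{\rm(i)} $\cW_0(n)=(2\pi)^{-1/2}n^{-5/2}$.

{\rm(ii)} With $h_j=j(n-j)\,[\,j(n-j)+2\,]$,
\[
g\Big(\sum_{j=1}^{n-1}h_j\Big)\cW_g(n)-24\,\partial_g\cW_g(n)
=\sum_{j=1}^{n-1}h_j\,\cW_g(j,n-j).
\]

{\rm(iii)} Let $g>0$, and let $v$ be the Euclidean projection of
$(X_j)_{j\in\ZZ_n}$ on $\{v:\Delta v\ge-g\}$. Let $e_i$, $i\in A$, be the
hat functions, which are linear between the points of $A$ and satisfy
$e_i(j)=1_{i=j}$ for $j\in A$. Let $M_A$ be their Gram matrix in
$\ell^2(\ZZ_n)$. On the event $\{j:\Delta v_j>-g\}=A$, the vector $v$ is
determined by $v_A=(v_i)_{i\in A}$, and $v_A$ has the density
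\begin{equation}\label{discrete}
\det M_A\;\Big(\prod_{i=1}^kn_i\Big)\,\cW_g(n_1,\ldots,n_k)\,
e^{-\|v\|^2/2}\,1_{\{\Delta v>-g\text{ on }A\}} .
\end{equation}
\end{proposition}

\begin{remark}
Part (i) uses the classical cyclic shift argument, as in \cite{Spitzer}.
Part (iii) is an instance of the decomposition of a Gaussian vector along
the faces of a polyhedron, see \cite{McMullen} and, for shape-restricted
regression, \cite{MW}. Weights of the type $\cW_0$ appear in the wetting
model of Caravenna and Deuschel \cite{CD}. In Section \ref{sec-line} we use
Nummelin's splitting of a non-negative kernel \cite{Nummelin}.
\end{remark}

\section{Proof of Proposition \ref{prop}}

We use twice the fact that the matrix of $-\Delta$ on $m-1$ consecutive
sites, with zero boundary values, has determinant $m$.

(i) Consider the measure $\prod_j\varphi(\Delta z_j)\,dz$ on $\RR^{\ZZ_n}$
modulo constants, with representatives chosen so that $z_0=0$. The change
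of variables to $(\Delta z_1,\ldots,\Delta z_{n-1})$ has Jacobian $n$, and
$\Delta z_0$ is minus the sum of the new variables. So the total mass is
$n^{-1}(2\pi n)^{-1/2}$. The measure is invariant under rotations of
$\ZZ_n$, and the minimum of $z$ is almost everywhere attained at a single
site. Hence the configurations with minimum at $0$ carry a fraction $1/n$
of the mass.

(ii) The quartic polynomial $h_j$ satisfies $h_0=h_n=0$, $h_{-1}=h_{n-1}$
and $h_{n+1}=h_1$. Viewed as a function on $\ZZ_n$, it therefore satisfies
$\Delta^2h_j=24$ for $j\ne0$. Let $F$ be the integrand of $\cW_g(n)$. Since
$z_0=0$,
\[
-\sum_{j=1}^{n-1}h_j\,\partial_{z_j}F
=\Big(g\sum_jh_j+\langle\Delta^2h,z\rangle\Big)F
=\Big(g\sum_jh_j+24\sum_jz_j\Big)F .
\]
Integrate over the orthant. On the left, $-\partial_{z_j}F$ gives the
integral of $F$ over the face $\{z_j=0\}$, which is $\cW_g(j,n-j)$.

(iii) By the Kuhn--Tucker conditions, $v$ is the projection of $X$ if and
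only if there is a vector $z$ with
\begin{equation}\label{KT}
v=X+\Delta z,\qquad \Delta v+g\ge0,\qquad z\ge0,\qquad
\langle z,\Delta v+g\rangle=0 .
\end{equation}
As $\sum_j(\Delta v_j+g)=ng>0$, the set $\{\Delta v>-g\}$ is non-empty. If
it equals $A$, then $z=0$ on $A$, and $v$ is the sum of
$\sum_{i\in A}v_ie_i$ and a vector depending only on $A$ and $g$. The event
in question is thus the image of the set
$\{\Delta v>-g\text{ on }A,\ z\ge0\}$ under the affine map
$(v_A,z_{A^c})\mapsto X=v-\Delta z$. On this set
\[
\|X\|^2=\|v\|^2+\|\Delta z\|^2-2\langle\Delta v,z\rangle
=\|v\|^2+\|\Delta z\|^2+2g\sum_jz_j .
\]
It remains to compute the Jacobian. Let $\Phi$ be the matrix with columns
$e_i$, and let $E$ have as columns the coordinate vectors of the sites of
$A^c$. The matrix $[\Phi,E]$ has determinant $\pm1$. Further,
$\Phi^\top\Delta E=0$, because $\Delta e_i=0$ off $A$. Hence
\[
[\Phi,E]^\top[\Phi,-\Delta E]=
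\begin{pmatrix}M_A&0\\ E^\top\Phi&-E^\top\Delta E\end{pmatrix},
\]
and the Jacobian is $\det M_A\prod_in_i$. Integrating out $z$ gives
\eqref{discrete}. \qed

\section{Proof of Theorem \ref{thm-area}}

\subsection{Factorization}

Successive excursions of $z$ interact through the slope at their common
endpoint. We first show that this interaction disappears in the limit.

\begin{lemma}\label{lem-factor}
The variables $\cA_n$ converge in law to a limit $\cA$. Define $w$ by
\eqref{wLambda}. There is a constant $C$ such that
\begin{equation}\label{Wbound}
\cW_g(n_1,\ldots,n_k)\le\prod_{i=1}^kCn_i^{-5/2}
\end{equation}
for all $g\ge0$, $k$ and $n_i$. Moreover, if $N\to\infty$,
$n_i/N\to\ell_i>0$ and $g=\gamma N^{-5/2}$, then
\begin{equation}\label{Wlimit}
N^{5k/2}\,\cW_g(n_1,\ldots,n_k)\to\prod_{i=1}^kw(\ell_i).
\end{equation}
\end{lemma}

\begin{proof}
For $u>0$ let $\PP_u$ be the law of the sequence with $z_0=0$, $z_1=u$ and
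$\Delta z_j=X_j$ for $j\ge1$. Put
$\rho_m(u)=\PP_u(z_1,\ldots,z_{m+1}>0)$. We use three known facts.
\begin{itemize}
\item $p_m^{(2)}\le Cm^{-1/4}$, by \cite[Theorem 1.1]{DDG}.
\item $m^{1/4}\rho_m(u)\to V(u)\in(0,\infty)$, by \cite[Theorem 1]{DW}.
\item Given $z_1,\ldots,z_{m+1}>0$, the pair
$(m^{-3/2}z_{j+1},m^{-1/2}(z_{j+1}-z_j))$, as a function of $j/m\in[0,1]$,
converges in law for the uniform topology. The limit is the meander of
integrated Brownian motion, which does not depend on $u$ \cite{BDW}.
\end{itemize}
By symmetry, $p_m^{(2)}$ is also the probability of staying positive.
Requiring the first $\lceil u\rceil$ steps to exceed $1$ shows that
$p^{(2)}_m\ge\PP(X_1>1)^{\lceil u\rceil}\rho_m(u)$. Hence
$\rho_m(u)\le Ce^{Cu}m^{-1/4}$.

For $n\ge9$, fix $z_0=z_n=0$, $z_1=u$, $z_{n-1}=u'$, and let
\[
K_{n,g}(u,u')=\int_{(0,\infty)^{n-3}}e^{-g\sum_jz_j}
\prod_{j=1}^{n-1}\varphi(\Delta z_j)\,dz_2\cdots dz_{n-2}.
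\]
Put $m=\lfloor n/3\rfloor$. The first $m$ factors of the product form the
$\PP_u$-density of $(z_2,\ldots,z_{m+1})$. The last $m$ factors form the
$\PP_{u'}$-density of the reversed sequence
$(z_{n-2},\ldots,z_{n-m-1})$. Given these two outer parts, the integral
over the remaining variables is a product $R_nR_n'$. Here $R_n$ is the
Gaussian transition density from $(z_m,z_{m+1})$ to
$(z_{n-m-1},z_{n-m})$. The factor $R_n'\le1$ is the expectation, under the
corresponding Gaussian bridge, of the area penalty of the middle part
times the indicator that this part is positive. The covariance matrix of
$(S^{(2)}_{j-1},S^{(2)}_j)$ has determinant $j^2(j^2-1)/12$. So
$R_n\le Cn^{-2}$, and
\begin{equation}\label{Kbound}
K_{n,g}(u,u')\le Cn^{-2}\rho_m(u)\rho_m(u')\le Ce^{C(u+u')}n^{-5/2}.
\end{equation}

Suppose that $gn^{5/2}\to x\ge0$, that the rescaled heights and slopes at
the two ends of the middle part converge, and that the limiting heights
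are positive. Then $n^2R_n$ converges, and the rescaled Gaussian bridge
converges in law to a bridge of integrated Brownian motion. The minimum of
this bridge has no atom at zero. Indeed, on each line in the direction of
a Cameron--Martin function which is positive in the interior, at most one
path has minimum zero. So $R_n'$ converges as well. The final height of
the meander is almost surely positive, because
\[
\PP_u(z_1,\ldots,z_{m+1}>0,\ z_{m+1}\le\eps m^{3/2})
\le C\eps\,\rho_{\lfloor m/2\rfloor}(u).
\]
Since $n^2R_nR_n'$ is bounded, we may pass to the limit in the expectation
over the two outer parts. This gives
\begin{equation}\label{Klimit}
n^{5/2}K_{n,g}(u,u')\to V(u)V(u')\Lambda_0(x),
\end{equation}
where $\Lambda_0$ is the Laplace transform of a finite measure on
$[0,\infty)$ which does not depend on $u$ or $u'$.

At a site $t\in A$ we have $\Delta z_t=z_{t-1}+z_{t+1}$. Therefore, when
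all $n_i\ge9$,
\[
\cW_g(n_1,\ldots,n_k)=\int_{(0,\infty)^{2k}}\prod_{i=1}^k
K_{n_i,g}(u_i,u_i')\,\varphi(u_i'+u_{i+1})\,du_i\,du_i',
\qquad u_{k+1}=u_1 .
\]
For $u,u'\ge0$ we have $\varphi(u+u')\le\sqrt{2\pi}\varphi(u)\varphi(u')$.
For arbitrary gaps, this bounds $\cW_g$ by a product of finite integrals,
one for each gap, and \eqref{Wbound} follows from \eqref{Kbound}. If
$n_i\to\infty$ and $gn_i^{5/2}\to x_i$, dominated convergence yields
\[
\cW_g(n_1,\ldots,n_k)\prod_in_i^{5/2}\to\prod_i\kappa\Lambda_0(x_i),
\qquad \kappa=\iint V(u)V(u')\varphi(u+u')\,du\,du' .
\]
Taking $k=1$ and $g=0$, Proposition \ref{prop}(i) identifies the constant
as $\kappa\Lambda_0(0)=(2\pi)^{-1/2}$. So \eqref{Wlimit} holds with
$\Lambda=\Lambda_0/\Lambda_0(0)$. Finally, for $g=xn^{-5/2}$,
\[
\EE e^{-x\cA_n}=
\frac{\iint\varphi(u)\varphi(u')K_{n,g}(u,u')\,du\,du'}
{\iint\varphi(u)\varphi(u')K_{n,0}(u,u')\,du\,du'}\to\Lambda(x)
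\]
by \eqref{Kbound} and \eqref{Klimit}.
\end{proof}

\subsection{The Painlev\'e equation}

Take $n=\lfloor N\ell\rfloor$ and $g=\gamma N^{-5/2}$ in Proposition
\ref{prop}(ii), and let $N\to\infty$. We have $\sum_jh_j\sim n^5/30$.
Convergence of Laplace transforms implies convergence of their derivatives
at $\gamma>0$. By \eqref{Wbound}, the terms on the right side are at most
$C(j(n-j))^{-1/2}$, so the Riemann sums converge. We arrive at
\begin{equation}\label{conv}
\frac{\gamma}{30}\,\ell^5w(\ell)-24\,\partial_\gamma w(\ell)
=\int_0^\ell t^2w(t)\,(\ell-t)^2w(\ell-t)\,dt .
\end{equation}

Next we check that $\Lambda$ is entire. The variable $\cA_n$ is a linear
functional, of norm at most one, of a standard Gaussian vector on a
subspace, conditioned to lie in a convex set. By the Brascamp--Lieb
inequality \cite{BL}, its variance is at most one under every exponential
tilt. Hence $\EE e^{x(\cA_n-\EE\cA_n)}\le e^{x^2/2}$. The means are bounded
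because the sequence is tight, so $\cA$ has all exponential moments.

We can thus write $w(\ell)=\sum_{k\ge0}c_k\gamma^k\ell^{(5k-5)/2}$, with
$c_0=(2\pi)^{-1/2}$. Apply the formal Laplace transform
$\ell^{\alpha-1}\mapsto\Gamma(\alpha)a^{-\alpha}$ to obtain the formal
power series in $\gamma$
\[
\sigma=\sum_{k\ge0}c_k\,\Gamma\Big(\frac{5k-3}{2}\Big)\gamma^ka^{(3-5k)/2}
=\frac13(2a)^{3/2}+O(\gamma).
\]
This transform turns multiplication by $\ell$ into $-\partial_a$, and
convolution into multiplication. So \eqref{conv} becomes
\begin{equation}\label{formal}
24\,\partial_\gamma\sigma+\frac{\gamma}{30}\,\sigma^{(5)}+(\sigma'')^2=0,
\end{equation}
where primes denote derivatives in $a$. This equation determines all terms
of $\sigma$ from the first.

Let $f=\sum_kf_k\gamma^ka^{(1-5k)/2}=\sqrt{2a}+O(\gamma)$ be the formal
solution of $\frac\gamma6f''+f^2=2a$, and put
$\tau=af-\frac16f^3-\frac{\gamma}{24}(f')^2$. Then $\tau'=f$. The terms of
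$\tau$ are multiples of $\gamma^ka^{(3-5k)/2}$, so
\[
5\gamma\,\partial_\gamma\tau=3\tau-2af
=f\Big(a-\frac{f^2}{2}\Big)-\frac\gamma8(f')^2
=\frac{\gamma}{12}ff''-\frac\gamma8(f')^2 .
\]
Using this, and differentiating the equation for $f$ twice, we get
\[
24\,\partial_\gamma\tau=\frac25ff''-\frac35(f')^2,\qquad
\frac{\gamma}{30}\,\tau^{(5)}=-\frac25ff''-\frac25(f')^2 .
\]
Hence $\tau$ solves \eqref{formal}. It has the same first term as
$\sigma$, so $\sigma=\tau$ and $\sigma'=f$.

Now let $\psi$ denote the left side of \eqref{area}. Then
$\psi=\sqrt{2a}+R(a)$, where $R$ is the Laplace transform of
$(2\pi\ell^3)^{-1/2}(1-\Lambda(\gamma\ell^{5/2}))$. This function is at
most $C\gamma\ell$, so $R(a)=O(a^{-2})$. Its formal transform is
$\sigma'-\sqrt{2a}$. After division by $a$, the differential equation in
\eqref{PI} reads
\[
2\sqrt2\,a^{-1/2}R+a^{-1}R^2+\frac{\gamma}{6}\,a^{-1}\psi''=0 .
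\]
The left side is the Laplace transform of a sum of convolutions of locally
integrable functions of polynomial growth. Each of these functions is an
everywhere absolutely convergent series in powers of $\ell$, so the
convolutions may be computed term by term. Since $\sigma'=f$, all
coefficients of the resulting series vanish. Thus $\psi$ satisfies
\eqref{PI}. Differentiating \eqref{area} gives \eqref{wdef}. \qed

\section{Proof of Theorem \ref{thm-circle}}

Suppose that $(y,Z)$ and $(\tilde y,\tilde Z)$ both solve \eqref{system}
on the circle. Then $Z-\tilde Z$ is of class $C^2$ and
\[
\int(y-\tilde y)^2=\int(Z-\tilde Z)\,d(\mu-\tilde\mu)\le0 .
\]
So $y=\tilde y$ and $Z-\tilde Z$ is constant. The constant is zero because
$\mu$ has mass $\gamma L>0$. This proves uniqueness.

For existence and the law, apply Proposition \ref{prop}(iii) with $N=n/L$
and $g=\gamma N^{-5/2}$. Let $y^N$ and $Z^N$ be the linear interpolations
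of
\[
y^N(j/N)=N^{1/2}v_j,\qquad Z^N(j/N)=N^{-3/2}z_j .
\]
Write $A=\{Nt_1,\ldots,Nt_k\}$ and $y_i=y^N(t_i)$. Then $y^N=\bar y$ at
all lattice points. In terms of the chord slopes
$m_i=(y_i-y_{i-1})/\ell_i$, the indicator in \eqref{discrete} requires that
\begin{equation}\label{kink}
m_{i+1}-m_i+\gamma(\ell_i+\ell_{i+1})/2>0\qquad\text{for all }i\bmod k .
\end{equation}
This says exactly that every $t_i$ is a kink. By \eqref{discrete}, the
probability of a given $(t_1,\ldots,t_k)$, with heights in
$dy_1\cdots dy_k$, is
\begin{equation}\label{scaled}
N^{-k}\,\det(M_A/N)\,\Big(\prod_i\ell_i\Big)\,
N^{5k/2}\cW_g(n_1,\ldots,n_k)\;
e^{-\frac1{2N}\sum_j\bar y(j/N)^2}\,dy_1\cdots dy_k .
\end{equation}
The powers of $N$ balance because the exponent $5/2=2+2\cdot\frac14$ of
Lemma \ref{lem-factor} contains twice the persistence exponent.

We claim that no mass is lost as $N\to\infty$. By \eqref{kink}, the
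sequence $m_i+\gamma(t_{i-1}+t_i)/2$ is increasing, and it gains
$\gamma L$ over a period. Since $\sum_i\ell_im_i=0$, it follows that
$|m_i|\le\gamma L$. In place of the heights, take as coordinates $y_1$ and
all the $m_i$ except that of a longest gap. The Jacobian is at most
$(k/L)\prod_i\ell_i$. The slopes range over a set of volume at most
$(3\gamma L)^{k-1}/(k-1)!$, and the Gaussian integral over $y_1$ is at most
$\sqrt{2\pi/L}$. Hadamard's inequality gives $\det(M_A/N)\le L^k$. So by
\eqref{Wbound}, with $C$ depending only on $L$ and $\gamma$,
\[
\PP\big(A=\{Nt_1,\ldots,Nt_k\}\big)\le
N^{-k}\,\frac{C^k}{k!}\prod_{i=1}^k\ell_i^{-1/2}.
\]
Summing over the positions shows that, uniformly in $N$, the number $k$ is
tight and $\PP(\min_i\ell_i\le\eps)\le C\sqrt\eps$. The heights are tight
as well, since $y^N$ is $2\gamma L$-Lipschitz and $\sum_jv_j=\sum_jX_j$.
This proves the claim.

Let $M$ be the Gram matrix in $L^2(\RR/L\ZZ)$ of the hat functions with
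nodes $t_i$. By \eqref{Wlimit}, $N^k$ times the density in \eqref{scaled}
converges to
\begin{equation}\label{Mform}
\det M\;e^{-\frac12\int_0^L\bar y^2}\prod_i\ell_iw(\ell_i),
\end{equation}
uniformly on compact sets where all gaps are positive. So \eqref{Mform} is
a probability density, and $y^N$ converges in law to the corresponding
function $\bar y$.

Put $\xi^N=N^{-1/2}\sum_jX_j\delta_{j/N}$. By \eqref{KT},
\[
(Z^N)''=N^{-1}\sum_jy^N(j/N)\delta_{j/N}-\xi^N,\qquad \min Z^N=0 .
\]
Donsker's theorem now shows that $Z^N$ is tight in the uniform topology.
The conditions \eqref{KT} pass to any joint limit of $(\xi^N,y^N,Z^N)$ and
become \eqref{system}. Hence a solution exists, and its law is given by
\eqref{Mform}.

It remains to show that $\det M$ is the bracket in \eqref{circle}. For
$k=1$ both equal $L$, and for $k=2$ both equal $L^2/12$. For $k\ge3$, the
matrix $M$ is cyclic tridiagonal. A gap of length $\ell$ contributes
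$\ell/3$ to the diagonal entry at each of its endpoints, and $\ell/6$ to
the entries joining them. In the expansion of $\det M$, the two cyclic
permutations give $-2\prod_i(-\ell_i/6)$. The other permutations that
contribute are products of disjoint transpositions of neighbours. Expand
the diagonal entries, and group the terms according to which of its two
gaps each node takes its factor from. A gap used by none, one or both of
its endpoints then has total weight $1$, $\ell/3$ or
$\ell^2/9-\ell^2/36=\ell^2/12$, respectively. The sum over all choices is
$\tr(T(\ell_1)\cdots T(\ell_k))$. \qed

\section{Proof of Theorem \ref{thm-main}}\label{sec-line}

\subsection{From the circle to the line}

We first show that the solution on a circle of length $L\ge6$ satisfies
\begin{equation}\label{moment}
\EE y(0)^2+\EE Z(0)\le C,
\end{equation}
with $C$ independent of $L$. Let $\tilde Z\ge0$ be any continuous function
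for which $\tilde y=\xi+\tilde Z''$ is continuous. Then
\[
\frac12\int\tilde y^2-\frac12\int y^2\ge\int y\,(\tilde Z-Z)''
=\int(\tilde Z-Z)(d\mu-\gamma\,dt)\ge-\gamma\int(\tilde Z-Z).
\]
Thus $\int(\frac12y^2+\gamma Z)\le\int(\frac12\tilde y^2+\gamma\tilde Z)$.
Let $\theta$ be supported in $[-1,1]$, equal to $-|t|/2$ near $0$, and
smooth elsewhere. Then $\theta''=\eta-\delta_0$ with $\eta$ smooth. Put
$D=\theta*\xi$ and $D^*(t)=\max_{|u-t|\le1}|D(u)|$, and let $\nu$ be a
smooth probability density supported in $[-1,1]$. We take
\[
\tilde Z=D+\nu*D^*\ge0,\qquad \tilde y=\eta*\xi+\nu''*D^* .
\]
The values of these functions at a point are square integrable, with laws
that do not depend on $L$. Rotation invariance gives \eqref{moment}.

Extend the solution periodically to $\RR$. The function
$y(t)+\gamma t^2/2$ is convex. So \eqref{moment} implies that the suprema
of $|y|$ and $|y'|$ over any bounded interval are tight. Since $Z(0)$ and
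$Z(1)$ are tight and $Z''=y-\xi$, the functions $Z$ are tight for locally
uniform convergence. Every joint limit point solves \eqref{system} on
$\RR$. By the uniqueness theorem of \cite{GJWa}, the periodic solution
therefore converges in law, as $L\to\infty$, to the one given by the
invelope.

On an interval of length $\ell$ without knots we have
$\int y^2\ge\gamma^2\ell^5/720$. So by \eqref{moment}, for $L\ge6$,
\begin{equation}\label{gap}
\PP\big(\text{no knot in }(t,t+\ell)\big)\le C\ell^{-4}.
\end{equation}
The same holds on the line, where \eqref{moment} follows from Fatou's
lemma. Similarly, $\int_0^Ly^2\ge\gamma^2(L/k)^5/720$ shows that the
number $k$ of knots on the circle tends to infinity in probability.

\subsection{The transfer operator}

A \emph{state} is a triple $\zeta=(x,s,j)\in\RR^2\times\{1,2\}$. It
records the height at a knot, the outgoing slope, and a matrix index. We
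integrate over states with Lebesgue times counting measure, and view
functions of a state as maps from $\RR^2$ to column vectors. For
$0\le a\le1$ define
\[
(\cT_af)(x,s)=\int_0^\infty d\ell\;e^{-a\ell}Q(x,s,\ell)
\int_{s-\gamma\ell}^\infty f\big(q_{x,s}(\ell),s'\big)\,ds' .
\]
This operator has the kernel
\[
\cT_a(\zeta,\zeta')=\sum_{\ell>0:\ q_{x,s}(\ell)=x'}
\frac{e^{-a\ell}\,Q(x,s,\ell)_{jj'}}{|s-\gamma\ell|}\;
1_{\{s'>s-\gamma\ell\}} .
\]
For fixed $x$ and $x'$ we have $s=(x'-x)/\ell+\gamma\ell/2$, whence
\begin{equation}\label{change}
\frac{\ell^2w(\ell)}{|s-\gamma\ell|}\,|ds|=\ell w(\ell)\,|d\ell| .
\end{equation}
The kernel of $\cT_0^2$ is bounded below by a positive constant on every
compact set. To see this, go from $\zeta$ along a gap of length in $[1,2]$,
and then choose a slope in $[S,S+1]$ with $S$ large. The next parabola
comes down to the height $x'$ with a slope smaller than $s'$.

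For $a>0$, let $\PP_a$ be the law of the periodic solution when $L$ is an
independent exponential variable of rate $a$. Let $\PP_a^*$ be the measure
obtained by keeping only the trace in the bracket of \eqref{circle}. The
trace is at least $2\prod_i(\ell_i/3)$, so
$|d\PP_a^*/d\PP_a-1|\le2^{1-k}$. Hence $\PP_a^*$ has mass at most $2$, and
\begin{equation}\label{TV}
\|\PP_a^*-\PP_a\|_{\rm TV}\to0\qquad\text{as }a\to0 .
\end{equation}
Fix $r\ge0$, and number the knots so that $t_0\le-r<t_1$. Expanding the
trace attaches an index $j_i$, and thus a state $\zeta_i=(y_i,s_i,j_i)$,
to each knot. In the variables $t_0,\ell_1,\ldots,\ell_k$ the constraint
$\sum_i\ell_i=L$ disappears. By Theorem \ref{thm-circle} and
\eqref{change}, on configurations with $k$ knots per period,
\begin{equation}\label{loop}
d\PP_a^*=a\,1_{\{t_0\le-r<t_0+\ell_1\}}\,dt_0
\prod_{i=1}^k\cT_a(\zeta_{i-1},\zeta_i)\,d\zeta_i,
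\qquad\zeta_k=\zeta_0 .
\end{equation}
Here each term in the sum defining $\cT_a(\zeta_{i-1},\zeta_i)$ carries
its own value of $\ell_i$.

Choose non-zero, bounded, compactly supported functions $\chi_1,\chi_2\ge0$
such that $2\chi_1(\zeta)\chi_2(\zeta')$ is at most the contribution of the
lengths $\ell\ge1$ to $\cT_1(\zeta,\zeta')$. Small multiples of the
indicators of suitable boxes will do. Put
$\tilde\cT_a=\cT_a-\chi_1\otimes\chi_2\ge\frac12\cT_a$ and
\[
\tilde N_a=\sum_{m\ge1}\tilde\cT_a^m,\qquad
h_a=\chi_1+\tilde N_a\chi_1,\qquad
\pi_a=\chi_2+\chi_2\tilde N_a,\qquad
b_a=\langle\chi_2,h_a\rangle=\langle\pi_a,\chi_1\rangle .
\]
As $a\downarrow0$, all of these increase to their values at $a=0$.
Expanding the powers of $\cT_a=\tilde\cT_a+\chi_1\otimes\chi_2$ gives
\begin{equation}\label{renewal}
N_a:=\sum_{m\ge1}\cT_a^m=\tilde N_a+(h_a\otimes\pi_a)\sum_{m\ge0}b_a^m .
\end{equation}
Restricting \eqref{loop} to $\ell_1\ge1$, we find that for $a>0$,
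\[
2\ge2a\,\langle\chi_2,(I+N_a)\chi_1\rangle=2a\sum_{m\ge1}b_a^m .
\]
So $b_a<1$ for $a>0$, and $b_0\le1$. By the lower bound on $\cT_0^2$, both
$\tilde\cT_0^2\chi_1$ and $\chi_2\tilde\cT_0^2$ are bounded away from zero
on compact sets. Hence $b_0\le1$ implies that $h_0$, $\pi_0$ and the kernel
$\tilde N_0$ are locally integrable. We write $c_a=a/(1-b_a)$.

\subsection{The law of a window}

Let $t_n$ be the first knot after $r$. We call
$\omega=(t_0,\ldots,t_n;\zeta_0,\ldots,\zeta_n)$ the \emph{window}. On the
set of possible windows, in which $t_1,\ldots,t_{n-1}$ are kinks and
$s_n>\bar y'(t_n-)$, define the measure
\[
d\Omega=e^{-\frac12\int_{t_0}^{t_n}\bar y^2}
\prod_{i=1}^n\ell_iw(\ell_i)\,T(\ell_i)_{j_{i-1}j_i}\;
dt_0\cdots dt_n\,dy_0\cdots dy_n\,ds_n .
\]
Integrate out the other $k-n$ gaps in \eqref{loop}. On $\{n<k\}$, the
distribution of the window under $\PP_a^*$ is then
\begin{equation}\label{window}
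a\,e^{-a(t_n-t_0)}N_a(\zeta_n,\zeta_0)\,d\Omega .
\end{equation}
Mark the gaps independently, the $i$-th one with probability
$\chi_1(\zeta_{i-1})\chi_2(\zeta_i)/\cT_a(\zeta_{i-1},\zeta_i)$. Let $F$ be
the event that some gap with $n<i\le k$ is marked. In \eqref{window}, the
event $F$ corresponds to the second term of \eqref{renewal}, and its
complement to the first term.

\begin{lemma}\label{lem-mark}
As $a\to0$ we have $\PP_a^*(F)\to1$ and $\liminf c_a>0$.
\end{lemma}

\begin{proof}
In this proof we enlarge the window, by letting $t_n$ be the first knot
after $\max(r,t_1+1)$. This can only shrink $F$, and \eqref{window} remains
valid. Let $\mathcal B_K$ be the set of windows contained in $[-K,K]$ for
which $|\bar y|$, $|\bar y'|$ and $|s_n|$ are at most $K$. By \eqref{gap},
\eqref{TV} and the tightness of $y$ and $y'$,
\begin{equation}\label{BK}
\lim_{K\to\infty}\limsup_{a\to0}\PP_a^*(\omega\notin\mathcal B_K)=0 .
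\end{equation}

We claim that the image of $\Omega|_{\mathcal B_K}$ under
$\omega\mapsto(\zeta_n,\zeta_0)$ has a bounded density. Replace the
coordinates $y_1,\ldots,y_n$ by $s_0,\ldots,s_{n-1}$. The density of
$\Omega$ is then at most $\prod_iC_K\ell_i^{-1/2}$. One of
$\ell_2,\ldots,\ell_n$ is at least $1/n$, so the initial slope of that gap
can be exchanged for the coordinate $y_n$ at the cost of a factor $n$.
Since $s_i+\gamma t_i$ is increasing, the remaining $n-2$ slopes among
$s_1,\ldots,s_{n-1}$ range over a volume at most $C_K^n/(n-2)!$.
Integrating over $t_0$ and the $\ell_i$, we bound the density by
$\sum_{n\ge2}n^2C_K^n/(n-2)!$, which proves the claim.

This density also has compact support. Thus $\tilde N_0(\zeta_n,\zeta_0)$
and $h_0(\zeta_n)\pi_0(\zeta_0)$ are $\Omega$-integrable on $\mathcal B_K$.
If $\omega\in\mathcal B_K$ and $L>2K$, then $n<k$. Consequently
\[
\PP_a^*(\omega\in\mathcal B_K,\ F^c)\le C_Ka,\qquad
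\PP_a^*(\omega\in\mathcal B_K,\ F)\le C_Kc_a .
\]
Both assertions now follow from \eqref{TV} and \eqref{BK}.
\end{proof}

Return to the original window. On $F$ its distribution is
\[
c_a\,e^{-a(t_n-t_0)}h_a(\zeta_n)\pi_a(\zeta_0)\,d\Omega ,
\]
and the total mass tends to one. The factor following $c_a$ increases as
$a\downarrow0$. By Lemma \ref{lem-mark} and monotone convergence, $c_a$ has
a limit $c\in(0,\infty)$, which does not depend on $r$. By \eqref{TV}, the
law of the window under $\PP_a$ converges in total variation to
\begin{equation}\label{limitlaw}
c\,h_0(\zeta_n)\,\pi_0(\zeta_0)\,d\Omega,
\end{equation}
summed over the indices $j_i$. In particular, for every $r$, the law of
$y$ on $[-r,r]$ converges in total variation. We have already identified
its weak limit with that given by the invelope. Together with \eqref{gap},
this shows that the knots of the invelope are locally finite and unbounded
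in both directions, and that its window has the law \eqref{limitlaw}.

\subsection{The boundary factors and the contact set}

Since $1-b_a=a/c_a\to0$, we have $b_0=1$. Therefore
$\cT_0h_0=\tilde\cT_0h_0+\chi_1=h_0$, and likewise $\pi_0\cT_0=\pi_0$.

Let $f\ge0$ be any almost everywhere finite solution of $\cT_0f=f$. Then
$\lambda=\langle\chi_2,f\rangle$ is finite, and iterating
$f=\lambda\chi_1+\tilde\cT_0f$ gives $f\ge\lambda h_0$. The difference
$f-\lambda h_0$ is a non-negative solution orthogonal to $\chi_2$. It is
then orthogonal to the positive function $\chi_2\cT_0^2$, so it vanishes
almost everywhere. In the same way, $\pi_0$ is the only non-negative,
almost everywhere finite solution of $\pi\cT_0=\pi$, up to a factor.

The formulas
\[
G(x,s)=\int_s^\infty f(x,s')\,ds',\qquad
f(x,s)=\int_0^\infty Q(x,s,\ell)\,G\big(q_{x,s}(\ell),s-\gamma\ell\big)\,d\ell
\]
give a bijection between the non-negative, almost everywhere finite
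solutions of $\cT_0f=f$ and those of \eqref{Geq}. This proves (b).

Let $G$ correspond to $h_0$, and put $\pi(x,s)=JG(x,-s)$. Suppose that a
gap of length $\ell$ starts with height and slope $(x,s)$ and ends with
$(x',p)$. The map $(x,s)\mapsto(x',p)$ preserves area. The reversed
parabola runs from $(x',-p)$ to $(x,-s)$, and
$Q(x,s,\ell)^\top J=JQ(x',-p,\ell)$. Hence
\begin{align*}
(\pi\cT_0)(x',s')&=\int_{-\infty}^{s'}dp\int_0^\infty d\ell\;
JQ(x',-p,\ell)\,G(x,-s)\\
&=J\int_{-\infty}^{s'}h_0(x',-p)\,dp=\pi(x',s').
\end{align*}
So $\pi_0$ is a positive multiple of $\pi$. In \eqref{limitlaw}, integrate
$s_n$ over $(\bar y'(t_n-),\infty)$, sum over the indices, and absorb the
constant into $G$. The result is \eqref{line}, which proves (c).

To complete the proof of (a), we show that $Z$ vanishes only at knots. Fix
a compact interval $I$ and a smooth, compactly supported function
$\phi\ge0$ which is positive on $I$. Let $E$ be the event that the support
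of $\phi$ contains no knot while $Z$ has a zero in $I$. If $\xi\in E$ and
$u>0$, then $(y,Z+u\phi)$ solves \eqref{system} for the noise
$\xi-u\phi''$, and $Z+u\phi>0$ on $I$. The law of this noise is equivalent
to that of $\xi$. So by uniqueness, for each $u>0$, almost surely $\xi$
and $\xi-u\phi''$ do not both belong to $E$. By Fubini's theorem, almost
every line parallel to $\phi''$ meets $E$ in a null set. Thus $\PP(E)=0$.
Countably many choices of $I$ and $\phi$ cover every zero of $Z$ which is
not a knot. \qed

\begin{thebibliography}{99}
\small

\bibitem{BRW} F.~Balabdaoui, K.~Rufibach and J.~A.~Wellner. Limit
distribution theory for maximum likelihood estimation of a log-concave
density. \emph{Ann. Statist.} 37 (2009).

\bibitem{BDW} M.~B\"ar, J.~Duraj and V.~Wachtel. Invariance principles for
integrated random walks conditioned to stay positive. \emph{Ann. Appl.
Probab.} 33 (2023).

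\bibitem{Bertoin} J.~Bertoin. The inviscid Burgers equation with Brownian
initial velocity. \emph{Comm. Math. Phys.} 193 (1998).

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb. On extensions of the
Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.}
22 (1976).

\bibitem{CD} F.~Caravenna and J.-D.~Deuschel. Pinning and wetting
transition for (1+1)-dimensional fields with Laplacian interaction.
\emph{Ann. Probab.} 36 (2008).

\bibitem{CJ} P.~Chassaing and S.~Janson. The center of mass of the ISE and
the Wiener index of trees. \emph{Electron. Commun. Probab.} 9 (2004).

\bibitem{DDG} A.~Dembo, J.~Ding and F.~Gao. Persistence of iterated partial
sums. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49 (2013).

\bibitem{DW} D.~Denisov and V.~Wachtel. Exit times for integrated random
walks. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51 (2015).

\bibitem{G89} P.~Groeneboom. Brownian motion with a parabolic drift and
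Airy functions. \emph{Probab. Theory Related Fields} 81 (1989).

\bibitem{GJ} P.~Groeneboom and G.~Jongbloed. Some developments in the
theory of shape constrained inference. \emph{Statist. Sci.} 33 (2018).

\bibitem{GJW99} P.~Groeneboom, G.~Jongbloed and J.~A.~Wellner. Integrated
Brownian motion, conditioned to be positive. \emph{Ann. Probab.} 27 (1999).

\bibitem{GJWa} P.~Groeneboom, G.~Jongbloed and J.~A.~Wellner. A canonical
process for estimation of convex functions: the ``invelope'' of integrated
Brownian motion $+\,t^4$. \emph{Ann. Statist.} 29 (2001), 1620--1652.

\bibitem{GJWb} P.~Groeneboom, G.~Jongbloed and J.~A.~Wellner. Estimation of
a convex function: characterizations and asymptotic theory. \emph{Ann.
Statist.} 29 (2001), 1653--1698.

\bibitem{JK} N.~Joshi and A.~V.~Kitaev. On Boutroux's tritronqu\'ee
solutions of the first Painlev\'e equation. \emph{Stud. Appl. Math.} 107
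(2001).

\bibitem{Louchard} G.~Louchard. Kac's formula, L\'evy's local time and
Brownian excursion. \emph{J. Appl. Probab.} 21 (1984).

\bibitem{McMullen} P.~McMullen. Non-linear angle-sum relations for
polyhedral cones and polytopes. \emph{Math. Proc. Cambridge Philos. Soc.}
78 (1975).

\bibitem{MW} M.~Meyer and M.~Woodroofe. On the degrees of freedom in
shape-restricted regression. \emph{Ann. Statist.} 28 (2000).

\bibitem{Nummelin} E.~Nummelin. \emph{General Irreducible Markov Chains and
Non-Negative Operators}. Cambridge University Press, 1984.

\bibitem{Sinai} Ya.~G.~Sinai. Distribution of some functionals of the
integral of a random walk. \emph{Theoret. and Math. Phys.} 90 (1992).

\bibitem{SinaiB} Ya.~G.~Sinai. Statistics of shocks in solutions of
inviscid Burgers equation. \emph{Comm. Math. Phys.} 148 (1992).

\bibitem{Spitzer} F.~Spitzer. A combinatorial lemma and its application to
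probability theory. \emph{Trans. Amer. Math. Soc.} 82 (1956).

\end{thebibliography}
\end{document}
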